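\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\newtheorem*{question}{Question}

\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\bB}{{\bf B}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\hK}{\hat K}
\newcommand{\mm}{/\!/}
\newcommand{\TMF}{{\rm TMF}}
\newcommand{\Tmf}{{\rm Tmf}}
\newcommand{\Ell}{{\rm Ell}}
\newcommand{\an}{{\rm an}}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spl}{Spl}
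\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Tot}{Tot}

\begin{document}

\title{Loopspaces at the cusp of equivariant elliptic cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that the completed $K$-theory of a free loopspace, taken
equivariantly for the loop group and for rotations, is the $q$-expansion of
equivariant topological modular forms. The equivalence is integral and
multiplicative, and it holds for every compact Lie group. The main tool is
a sheaf of ring spectra which records the energy of a $K$-class as the
holonomy of a loop varies; its properties are proved in an appendix. Using
the sections of positive energy, we extend equivariant topological modular
forms across the cusp, to a theory $\Tmf_G$ which is dualizable on every
finite $G$-complex.
\end{abstract}

\maketitle

\begin{center}
{\bf Introduction}
\end{center}

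\noindent
When a compact Lie group $G$ acts on a manifold $M$, the loop group $LG$ acts
on the free loopspace $LM$, and the circle $\T$ rotates both. Since
Grojnowski's note \cite{Gr} it has been expected that the $K$-theory of $LM$,
equivariant for all of this symmetry, is the $G$-equivariant elliptic
cohomology of $M$, written as a series in the character $q$ of $\T$.
Kitchloo and Morava \cite{KM} made this precise for trivial $G$: once $K_\T$
is tensored with $\Z((q))$, only the constant loops contribute. They viewed
the result as the $q$-expansion of a theory with modular coefficients. For
nontrivial $G$ they introduced a Tits building ${\bf A}(LG)$, which replaces
$LG$ by finitely many compact subgroups. \bigskip

\noindent
The modular theory now exists. Following Lurie \cite{L1}, Gepner and Meier
\cite{GM} have defined $\TMF_G(M)$ for all compact Lie groups, by spectral
algebraic geometry; they point out that no geometric construction of it is
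known. Our first result (Theorem \ref{qexp}) is that at the Tate curve the
loopspace provides one. For every finite $G$-complex $M$ there is a natural
equivalence of $E_\infty$-rings
\[
KU((q)) \otimes_{\TMF} \TMF_G(M) \;\simeq\;
\hK_{\T \ltimes LG}\bigl(LM \times {\bf A}(LG)\bigr),
\]
where $\hK$ is the completed $K$-theory of \cite{KM}. No primes are inverted.
[As written, the right side assumes $G$ simple and simply connected. In
general one must allow loops in nontrivial bundles, as in \S 1.] \bigskip

\noindent
The right side has a structure which is invisible on the left: its classes
have an {\bf energy}. This is what is needed to say when an equivariant
topological modular form is {\bf holomorphic at the cusp}. The recipe of
\cite{GM} does not settle that question, because the nodal cubic is not a
group, and its smooth locus is not proper. Our second result (Theorem
\ref{cusp}) constructs, for all compact Lie groups at once, a multiplicative
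cohomology theory $\Tmf_G$ which refines the compactified theory $\Tmf$. On
a finite $G$-complex it is a dualizable $\Tmf$-module. Away from the cusp it
is $\TMF_G$, and at the cusp it is the positive-energy $K$-theory of the
loopspace. \bigskip

\noindent
There is a good deal of earlier work on the first question. The relation
between loop groups and the Tate curve is developed by Ando \cite{An}, and by
Lurie \cite[\S 5]{L1}. Over the complex numbers there are constructions by
Kitchloo \cite{Ki} and by Berwick-Evans and Tripathy \cite{BET}. Integral
theories built from constant loops are due to Devoto \cite{De} and Ganter
\cite{Ga1} for finite groups, and to Huan \cite{Hu} and Luecke \cite{Lue} for
compact ones; Luecke's idea of a completion which varies with the holonomy is
close to our \S 2. A spectral Tate curve, and its use in compactifying the
moduli stack, are sketched in \cite[\S 4.3]{L1}. Davies and Linskens
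\cite{DL} construct such a curve, and with it a global $q$-expansion map out
of $\TMF$; see also Hill and Lawson \cite{HL}. What we add is the integral
identification of the target with the $K$-theory of loops, and the
equivariant theory at the cusp. \bigskip

\noindent
In the first section we recall the two theories to be compared. In the second
we introduce energy. In \S 3 we build a spectral Tate curve out of the
$K$-theory of loops, and in \S 4 we prove the finiteness theorems needed for
nonabelian groups. The extension across the cusp is in \S 5. We treat
cohomology theories on $G$-spaces throughout; twistings by a level, and
$RO(G)$-gradings, are not considered.

\section{The loopspace of a quotient}

\noindent
All limits are homotopy limits. An {\bf orbispace} is a presheaf on the
global orbit category, whose objects are the stacks $\bB H$ for compact Lie
groups $H$ \cite[\S 2]{GM}. A $G$-space $M$ has a quotient $M \mm G$, and
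$\Map(\bB H, M\mm G)$ is the Borel construction for $G$ acting on
$\coprod_{\varphi : H \to G} M^\varphi$. In particular
$\Map(\bB H,\bB A) = \Hom(H,A) \times BA$ for abelian $A$. We write $\hat A$
for the character group. \bigskip

\noindent
An oriented spectral elliptic curve $E$ over an $E_\infty$-ring $R$ defines
a functor $\bB A \mapsto E_A = \Hom(\hat A,E)$ on compact abelian Lie groups,
and a cohomology theory
\[
\Ell_R(X) = \lim_{\bB A \to X} \Gamma(E_A,\cO).
\]
The universal curve gives $\TMF(X)$, and $\TMF_G(M) = \TMF(M \mm G)$. We use
the following facts. \medskip

\noindent {\bf E1} \cite[\S 3]{GM}.
A preoriented abelian group object $E$ is the same thing as a functor
$\bB T \mapsto E_T$ on tori which preserves finite products. It is extended
to abelian groups by right Kan extension; concretely, if $A$ is the kernel of
a surjection $T_0 \to T_1$, then $E_A$ is the fiber of $E_{T_0} \to E_{T_1}$.
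The preorientation is the induced map $BU(1) = \Map({\rm pt},\bB U(1)) \to
E(R)$. It is an orientation if it identifies ${\rm Spf}\, R^{BU(1)}$ with
the formal group of $E$. \medskip

\noindent {\bf E2} \cite[\S\S 6--9]{GM}.
A finite $A$-complex defines a quasicoherent sheaf on $E_A$. For a character
$\chi$, smashing with $S^\chi$ tensors the reduced sheaf with
$\chi^*\cO(-0)$, and the Euler class is the tautological map from this line
bundle to $\cO$. \medskip

\noindent {\bf E3} \cite{L2,MM}.
Oriented curves are classified by a spectral stack $\cM^{\rm or}$ with
underlying stack $\cM_{\rm ell}$. Taking global sections is a symmetric
monoidal equivalence from its quasicoherent sheaves to $\TMF$-modules.
\bigskip

\noindent
Now let $\T = \R/\Z$. The {\bf loopspace} $\cL X$ of an orbispace is the
orbispace over $\bB\T$ defined by
\[
\Map_{\bB\T}(\bB H,\cL X) = \Map(\T \mm H, X).
\]
If $H \to \T$ is onto, with kernel $H_0$, the right side is
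$\Map(\bB H_0,X)$.

Write $KU_H$ for the $H$-equivariant $K$-theory spectrum of a point. For
abelian $H$ let $\Pic(H) = \Map(\bB H,\bB U(1)) \simeq \hat H \times BU(1)$.
By Snaith's theorem \cite{Sn} the natural $E_\infty$-map
$\Sigma^\infty_+\Pic(H) \to KU_H$ becomes an equivalence on inverting the
Bott class $\beta$. So for any subset $N \subset \hat H$ we can define
\[
KU[N] = \Sigma^\infty_+\bigl(\Pic(H) \times_{\hat H} N\bigr)[\beta^{-1}],
\qquad \pi_* KU[N] = \Z[N][\beta^{\pm 1}].
\]
This is functorial in $(\bB H,N)$, and is an $E_\infty$-ring if $N$ is a
submonoid. For $H = \T$ we get $KU[q] \to KU[q^{\pm 1}] = KU_\T$. Completion
at $q$ gives $KU[[q]]$, and $KU((q)) = KU[[q]][q^{-1}]$.

\begin{defn}
For an orbispace $Y$ over $\bB\T$, let
\[
\hK(Y) = \lim_{\bB H \to Y} KU_H \otimes_{KU[q^{\pm 1}]} KU((q)),
\]
where $H$ runs over abelian groups which map onto $\T$.
\end{defn}

\noindent
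This functor takes colimits to limits. The next lemma identifies it with the
completed $K$-theory of \cite[\S 5]{KM}; for an infinite complex, it is the
limit of their pro-object.

\begin{lem}
If $K \to \T$ is a homomorphism of compact Lie groups and $Y$ is a finite
$K$-complex, then
$\hK(Y \mm K) \simeq KU_K(Y) \otimes_{KU[q^{\pm 1}]} KU((q))$.
\end{lem}

\begin{proof}
There is a natural map from right to left. Suppose first that $Y = K/H$ with
$H$ abelian. If $H$ maps onto $\T$, the map is an equivalence by definition.
If not, the limit is empty, and the right side vanishes because $1-q^n$ is a
unit in $\Z((q))$. This proves the lemma when $Y$ has abelian isotropy.

In general let $F$ be the flag manifold of a faithful representation of $K$.
Both sides take $Y$ to the totalization of their values on
$Y \times F^{\bullet+1}$. For the left side this holds because every abelian
subgroup has a fixed point in $F$. For the right side, holomorphic induction
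makes the augmented complex of $K$-groups exact, and $\Z((q))$ is flat over
$\Z[q^{\pm 1}]$.
\end{proof}

\noindent
Suppose for a moment that $G$ is simple and simply connected. The building
${\bf A}(LG) = {\rm hocolim}_I\, LG/H_I$ is assembled from finitely many
compact subgroups $H_I$, each preserved by $\T$. Every compact subgroup of
$\T \ltimes LG$ has a contractible fixed set in it \cite[\S 7]{KM}. The right
side of the formula in the introduction means
\[
\hK_{\T \ltimes LG}\bigl(LM \times {\bf A}(LG)\bigr) =
\lim_I \hK\bigl(LM \mm (\T \ltimes H_I)\bigr).
\]

\begin{lem}\label{building}
This ring spectrum is $\hK(\cL(M \mm G))$.
\end{lem}

\begin{proof}
Evaluation at the basepoint of the circle is adjoint to a map from
${\rm hocolim}_I\, LM \mm (\T \ltimes H_I)$ to $\cL(M \mm G)$. We compare
maps into both from $\bB H$, for $H$ surjecting onto $\T$. On the left, such
a map is a lift $\varphi : H \to \T \ltimes LG$ together with a point of
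$LM^\varphi \times {\bf A}(LG)^\varphi$, taken modulo $LG$. The second factor
is contractible. Every $G$-bundle on the circle is trivial, so what remains
classifies $H$-equivariant $G$-bundles on the circle, with an invariant
section of the associated $M$-bundle. Since $H$ acts transitively on the
circle, restriction to a fiber identifies this space with
$\Map(\bB H_0,M \mm G)$.
\end{proof}

\noindent
From now on $G$ is arbitrary, and we work with $\cL X$.

\section{Energy and holonomy}

\noindent
A representation of an extension $H$ of $\T$ has no energy until we lift the
generator of rotations to $H$. For abelian $H$, the lifts are the
one-parameter subgroups $s : \R \to H$ covering $\R \to \T$. Dually, they
form the affine space
\[
\Spl(H) = \{\, s \in \Hom(\hat H,\R) \;:\; s(q) = 1 \,\}.
\]
We call $s(h)$ the {\bf energy} of the character $h$. The value of the
one-parameter subgroup at $1 \in \R$ lies in $H_0$, and is its
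{\bf holonomy}. A {\bf polytope} will always be nonempty, compact and convex.

\begin{defn}
A {\bf test loop} in $X$ is a triple $(H,P,\varphi)$, where $H$ is a compact
abelian Lie group mapping onto $\T$, $P \subset \Spl(H)$ is a polytope, and
$\varphi : \bB H_0 \to X$ is a map. A morphism is a map $\bB H \to \bB H'$
over $\cL X$ which carries $P$ into $P'$. We write $\cT_X$ for the resulting
category.
\end{defn}

\noindent
Let $J$ be one of the intervals $[0,\infty)$, $(a,\infty)$ or $\R$, and put
\[
D^J(H,P) = KU[\, h \in \hat H : s(h) \in J \text{ for all } s \in P \,].
\]
This is a $KU[q]$-module, and an $E_\infty$-algebra when $J = [0,\infty)$. Let
\[
B^+(H,P) = D^{[0,\infty)}(H,P)^\wedge_q, \qquad B(H,P) = B^+(H,P)[q^{-1}].
\]
Thus $\pi_0 B^+$ consists of infinite sums of characters whose energy on $P$
is nonnegative and tends to infinity. Taking limits over $\cT_X$, we define
\[
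D^J(X) = \lim D^J(H,P), \quad K^+(X) = \lim B^+(H,P), \quad
K^{\an}(X) = \lim B(H,P).
\]
We call $K^+(X)$ the {\bf positive-energy $K$-theory} of the loopspace of $X$.
Each of these functors depends only on the values of $X$ on abelian groups,
and takes colimits in $X$ to limits. Each is therefore the limit of its
values on the $\bB A \to X$, with $A$ abelian.

The same is true of $\hK(\cL X)$. We may also compute it as a limit over
$\cT_X$, because the polytopes in $\Spl(H)$ form a filtered poset. Since $P$
is compact, $D^{[0,\infty)}(H,P)[q^{-1}] = KU_H$. Hence there are natural
$E_\infty$-maps
\[
\hK(\cL X) \longrightarrow K^{\an}(X) \longleftarrow K^+(X).
\]

\noindent
Finite covers of $P$ by polytopes generate a Grothendieck topology on
$\cT_X$; they are stable under pullback, since the maps between the spaces
$\Spl(H)$ are affine. The following three lemmas are proved in \S 6.

\begin{lem}\label{sheaf}
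Let $\cC$ be a finite set of polytopes with union $P$, closed under nonempty
intersections. Then $D^J(H,P) \simeq \lim_{Q \in \cC} D^J(H,Q)$. Consequently
$D^J$, $B^+$ and $B$ are sheaves.
\end{lem}

\noindent
A test loop in $\bB A$ has a holonomy map $P \to A$. Conversely, let
$\sigma$ be a polytope embedded affinely in $A$. Define $H_\sigma$ by its
character group
\[
\hat H_\sigma = \{\, (\lambda,e) : \lambda \in \hat A,\; e : \sigma \to \R
\text{ a continuous lift of } \lambda|_\sigma : \sigma \to \R/\Z \,\},
\]
with $q = (0,1)$. The kernel of $H_\sigma \to \T$ is $A$, and evaluation of
$e$ embeds $\sigma$ in $\Spl(H_\sigma)$. So $(H_\sigma,\sigma)$ is a test loop
in $\bB A$. By a triangulation of $A$ we mean a finite one, by affinely
embedded simplices with rational vertices.

\begin{lem}\label{charts}
The object $(H_\sigma,\sigma)$ is terminal among the test loops in $\bB A$
whose holonomy lies in $\sigma$. If $\Delta$ is a triangulation of $A$, then
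for every sheaf $\Phi$ on $\cT_{\bB A}$,
\[
\lim_{\cT_{\bB A}} \Phi \;\simeq\; \lim_{\sigma \in \Delta}
\Phi(H_\sigma,\sigma).
\]
\end{lem}

\begin{lem}\label{abelian}
Let $\Sigma = 1 + q\Z[q]$, and suppose that $N$ annihilates $\pi_0 A$. For
$J \neq \R$, each $\Sigma^{-1}\pi_i D^J(\bB A)$ is finitely generated over
$\Sigma^{-1}\Z[q]$. If $-1/N \leq a < 0$, the map
$D^{[0,\infty)}(\bB A) \to D^{(a,\infty)}(\bB A)$ becomes an equivalence on
inverting $\Sigma$.
\end{lem}

\begin{cor}\label{compare}
{\rm (i)} For $J = (a,\infty)$ with $-1/N \leq a < 0$, the natural maps
\[
K^+(X) \longrightarrow D^J(X)^\wedge_q \longleftarrow
D^J(X) \otimes_{KU[q]} KU[[q]]
\]
are equivalences when $X = \bB A$. The homotopy groups of $K^+(\bB A)$ are
finitely generated over $\Z[[q]]$, and
$K^+(\bB A)[q^{-1}] \simeq K^{\an}(\bB A)$.

{\rm (ii)} For every orbispace $X$, the map $\hK(\cL X) \to K^{\an}(X)$ is an
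equivalence.
\end{cor}

\begin{proof}
Neither $q$-completion nor tensoring with $KU[[q]]$ is affected by inverting
$\Sigma$, and the two agree on modules whose homotopy groups are finitely
generated over $\Sigma^{-1}\Z[q]$. So Lemma \ref{abelian} gives the first two
assertions of (i). It also shows that
\[
K^+(\bB A) \simeq D^{[0,\infty)}(\bB A) \otimes_{KU[q]} KU[[q]].
\]
By Lemma \ref{charts} all the limits involved are finite, so they commute
with inverting $q$ and with tensor products. Inverting $q$ therefore turns the
left side into $K^{\an}(\bB A)$ and the right side into $\hK(\cL\bB A)$. This
finishes (i), and proves (ii) for $X = \bB A$. The general case follows by
taking limits.
\end{proof}

\section{The Tate curve, from loops}

\noindent
Let $C$ be the classical Tate curve over $\Z((q))$, and let
$C_A = \Hom(\hat A,C)$, a flat projective group scheme. The point of this
section is that the rings $\pi_0 B(H_\sigma,\sigma)$ are affinoid charts for
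$C_A$. [A related picture for semistable bundles over the complex numbers is
due to Li and Nadler \cite{LN}.]

\begin{lem}\label{gaga}
A test loop in $\bB A$ determines a morphism
$u : \Spec \pi_0 B(H,P) \to C_A$, natural in the test loop and in $A$. If
$\Delta$ is a triangulation of $A$ and $U \subset C_A$ is an affine open, then
\[
{\lim_{\sigma \in \Delta}}^i\, \cO(u_\sigma^{-1}U) =
\begin{cases} \cO(U) & i = 0, \\ 0 & i > 0. \end{cases}
\]
\end{lem}

\begin{proof}
This is classical geometry. We work with adic spaces over $\Z((q))$, which
has the Noetherian ring of definition $\Z[[q]]$ \cite{Hub}. The construction
of the Tate curve \cite[VII]{DR} gives an isomorphism of groups
$C^{\an} \cong {\mathbb G}_m^{\an}/q^{\Z}$.

If $P$ has rational vertices, the monoid of characters with nonnegative energy
on $P$ is finitely generated. Then $\pi_0 B(H,P)$ is the ring of functions on
the affinoid in $\Hom(\hat H,{\mathbb G}_m^{\an})$ where $q$ goes to $q$ and
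those characters have absolute value at most one. Each character is a unit
in this ring, and so gives a point of $C$ with values in it. We get a
homomorphism from $\hat H/\langle q \rangle = \hat H_0$ to the group of such
points, and $u$ is its composite with $\varphi^* : \hat A \to \hat H_0$. For
general $P$ we restrict from any rational polytope containing it.

The function $\log|\cdot|/\log|q|$ takes $C_A^{\an}$ to
$\Hom(\hat A,\R/\Z) = A$. A homomorphism
$\hat A \to {\mathbb G}_m^{\an}/q^\Z$ lying over $\sigma$ lifts uniquely to a
point of the affinoid for $(H_\sigma,\sigma)$. So these affinoids form an open
cover of $C_A^{\an}$, and they intersect as the simplices do. Coherent sheaves
are acyclic on affinoids \cite[Theorem 2.5]{Hub}. Hence for coherent
${\mathcal F}$,
\[
{\lim_\sigma}^i\, u_\sigma^*{\mathcal F} = H^i(C_A^{\an},{\mathcal F}^{\an})
= H^i(C_A,{\mathcal F}).
\]
The last equality is the theorem on formal functions \cite[4.1.5]{EGA} for a
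projective model over $\Z[[q]]$, with $q$ inverted. The outer equality extends
to quasicoherent sheaves by filtered colimits. Apply it to the direct image of
$\cO_U$.
\end{proof}

\noindent
There is also a symmetry to keep track of. Reversing loops replaces
$H \to \T$ by its inverse, and $P$ by $-P$; complex conjugation inverts
characters. Doing both preserves energy and fixes $q$. These operations come
from commuting actions of $C_2$ on the group $\T$ and on the group $U(1)$
defining $\Pic$. So $C_2$ acts on $K^+(X)$ and $K^{\an}(X)$, naturally in $X$.
For a point, the homotopy fixed points are $KO[[q]]$ and $KO((q))$.

\begin{thm}\label{tate}
There is an oriented spectral elliptic curve $E$ over $R = KU((q))$, with
underlying curve $C$, and a natural equivalence of $E_\infty$-rings
\[
\Ell_R(X) \simeq K^{\an}(X) \simeq \hK(\cL X)
\]
for all orbispaces $X$. The classifying map $\Spec R \to \cM^{\rm or}$ is
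$C_2$-invariant, compatibly with the action on $K^{\an}$.
\end{thm}

\begin{proof}
For an open set $U \subset C_A$, put
\[
\cO_A(U) = \lim_{\cT_{\bB A}} \Gamma\bigl(u^{-1}U,\;\cO_{\Spec B(H,P)}\bigr).
\]
This is a Zariski sheaf of $E_\infty$-$R$-algebras on $C_A$, and the ringed
space ${\mathcal E}(\bB A) = (C_A,\cO_A)$ is functorial in $\bB A$. By
construction its global sections are $K^{\an}(\bB A)$.

Suppose $U$ is affine. The term of the limit at a polytope $Q \subset P$ is
obtained from the term at $P$ by tensoring with $B(H,Q)$ over $B(H,P)$. So
by Lemma \ref{sheaf} these terms form a sheaf on $\cT_{\bB A}$. Lemmas
\ref{charts} and \ref{gaga} now give
\[
\pi_* \cO_A(U) = \cO(U)[\beta^{\pm 1}].
\]
Thus ${\mathcal E}(\bB A)$ is a spectral scheme, flat over $R$, with
underlying scheme $C_A$.

A map of flat spectral $R$-schemes is an equivalence if it is an isomorphism
of underlying schemes. Hence ${\mathcal E}$ preserves finite products. A
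surjection of tori induces a flat map $C_{T_0} \to C_{T_1}$, so
${\mathcal E}$ also takes its kernel to the fiber. By E1,
$E = {\mathcal E}(\bB U(1))$ is a preoriented spectral elliptic curve, and
${\mathcal E}(\bB A) \simeq E_A$ naturally in $\bB A$.

To see that $E$ is oriented, take $A = U(1)$ with character $z$, and the chart
$\sigma = \{0\}$. Its ring $B$ is the $q$-completion of $KU[q,z^{\pm 1}]$, with
$q$ inverted. By Lemma \ref{charts} the preorientation factors through this
chart. The resulting map $B \to R^{BU(1)}$ sends $z$ to the tautological line
bundle. On $\pi_0$ it is completion at $z = 1$, with target
$\Z((q))[[z-1]]$, and $u$ identifies this with the completion of $C$ at the
origin.

We have shown that $\Ell_R$ and $K^{\an}$ agree naturally on the $\bB A$, so
they agree everywhere. The second equivalence is Corollary \ref{compare}.
Finally, the involution takes $u$ to $-u$. So $C_2$ acts on the pair
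$(R,{\mathcal E})$, and hence on the oriented curve, covering $-1$ on $C$.
\end{proof}

\noindent
We give $KU((q))$ the $\TMF$-algebra structure defined by this curve. We
expect $E$ to agree with the curve of \cite{DL}, but do not need this.

\section{Finiteness theorems}

\noindent
For a nonabelian group our theories are infinite limits, and we need to
commute them with tensor products. The method is descent from abelian
subgroups, in the spirit of \cite{MNN}.

Let $M$ be a finite $G$-complex. Embed $G$ in $U(n)$, with diagonal torus $T$,
and put
\[
Y = U(n) \times_G M, \qquad F = U(n)/T, \qquad Y^k = Y \times F^{k+1}.
\]
Then $Y \mm U(n) = M \mm G$. Each $Y^k$ has the homotopy type of a finite
$U(n)$-complex with isotropy groups conjugate into $T$. Every abelian subgroup
has a fixed point in $F$, so each of our theories takes $Y$ to the
totalization of its values on $Y^\bullet$. In this section we omit
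``$\mm\, U(n)$'' from the notation. \bigskip

\noindent
A tower of modules is {\bf pro-constant} if it is pro-isomorphic to a constant
tower. Such towers are closed under kernels, cokernels, extensions and flat
base change. They have no $\lim^1$, and the limit is a retract of one of the
terms. If the homotopy groups of a cosimplicial spectrum form a complex which
is exact in positive degrees, then $\{\pi_i \Tot^m\}_m$ is pro-constant: the
image of $\pi_i\Tot^{m+1}$ in $\pi_i\Tot^m$ maps isomorphically to $H^0$ of
that complex.

We will use this as follows. Suppose the towers $\{\pi_i\Tot^m\}$ are
pro-constant, and consist of finitely generated modules over a Noetherian
ring. Then $\pi_i\Tot$ is finitely generated, and $\Tot$ commutes with flat
base change.

\begin{prop}\label{finiteTMF}
The $\TMF$-module $\TMF_G(M)$ is dualizable, and
\[
KU((q)) \otimes_{\TMF} \TMF_G(M) \simeq \Ell_{KU((q))}(M \mm G).
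\]
\end{prop}

\noindent
[Dualizability was conjectured in \cite{GM}, and has been announced by its
authors; cf.\ \cite{LY}. We include the argument because we need the base
change statement. The use of divisors is standard, cf.\ \cite{Ga2}.]

\begin{proof}
Let $R$ be an even, weakly periodic $E_\infty$-ring with $\pi_0R$ Noetherian,
carrying an oriented curve $E$. Write $E^0$ for the underlying curve, and let
$S = {\rm Sym}^n E^0$. The map $(E^0)^n \to S$ is finite and faithfully flat.
A representation $V = \bigoplus_{i=1}^n \chi_i$ of an abelian group $A$ defines
a divisor $D_V$, the sum of the graphs of the $\chi_i$, and thus a map
$c : E^0_A \to S$.

We claim that the sheaf on $E_A$ defined by the flag manifold of $V$ is even,
with $\pi_0$ the functions on $E^0_A \times_S (E^0)^n$. Indeed, the flag
manifold is the quotient by $T$ of the space of unitary frames, which is a
tower of $n$ sphere bundles. The $j$th is the sphere bundle of
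$\Hom(L_j,\, V \ominus L_1 \ominus \dots \ominus L_{j-1})$, where the $L_i$ are
the standard characters of $T$. This bundle is stably a difference of
representations. By E2 its Thom sheaf is invertible, and its Euler class cuts
out the residual divisor $D_V - x_1 - \dots - x_{j-1}$ in the $j$th copy of
$E^0$. The Gysin sequences therefore produce the scheme of orderings of $D_V$,
which is the fiber product claimed.

Let $W \subset S$ be an affine open, with preimage $\tilde W$ in $(E^0)^n$.
For a $U(n)$-space $Z$, let $\Gamma_W(Z)$ be the limit of
$\Gamma(c^{-1}W,\cO_{E_A})$ over the maps $\bB A \to Z \mm U(n)$. If $Z$ is a
finite complex over $F$, then
\[
\pi_*\Gamma_W(Z \times F) = \pi_*\Gamma_W(Z) \otimes_{\cO(W)} \cO(\tilde W).
\]
For orbits this is the claim just proved, and the general case follows by
induction over cells. So $\pi_*\Gamma_W(Y^\bullet)$ is the complex of a
descent datum along $\tilde W \to W$, and is exact in positive degrees. Taking
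a finite affine cover of $S$, we conclude that the towers
$\{\pi_i\Tot^m \Ell_R(Y^\bullet)\}$ are pro-constant.

Each $E_A$ is proper and flat over $R$. So each $\Ell_R(Y^k)$ has finitely
generated homotopy groups and commutes with flat base change, and the same now
follows for $\Ell_R(Y)$. The affine \'etale charts of $\cM_{\rm ell}$ are
regular of finite dimension. Hence $R \mapsto \Ell_R(Y)$ is a perfect
quasicoherent sheaf on $\cM^{\rm or}$, with global sections $\TMF_G(M)$. The
map $\Spec \Z((q)) \to \cM_{\rm ell}$ is flat, so the pullback of this sheaf
to $KU((q))$ is $\Ell_{KU((q))}(Y)$. Now apply E3.
\end{proof}

\noindent
Combining this with Theorem \ref{tate} and Lemma \ref{building}, we obtain the
first main result.

\begin{thm}\label{qexp}
For every compact Lie group $G$ and every finite $G$-complex $M$, there is an
equivalence of $E_\infty$-rings
\[
KU((q)) \otimes_{\TMF} \TMF_G(M) \;\simeq\; \hK(\cL(M \mm G)),
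\]
natural in the orbispace $M \mm G$. If $G$ is simple and simply connected, the
right side is $\hK_{\T \ltimes LG}(LM \times {\bf A}(LG))$. \qed
\end{thm}

\begin{ex}
Let $G = SU(2)$ and let $M$ be a point. The quotient of the building is an
interval. The representation rings of its two vertex groups are the
$\Z[q^{\pm 1}]$-submodules of $\Z[q^{\pm 1},z^{\pm 1}]$ spanned by $1$ and the
$z^n + z^{-n}$, and by $1$ and the $z^n + q^nz^{-n}$. Before completion, then,
\[
K^0 = \Z[q^{\pm 1}], \qquad K^1 = \bigoplus_{n > 0} \Z[q^{\pm 1}]/(1-q^n).
\]
Completion kills $K^1$ and leaves $KU((q))$. This is the cohomology of
$C/\!\pm 1 = {\mathbb P}^1$, as it should be.
\end{ex}

\noindent
We also need finiteness in positive energy. Here the space of conjugacy
classes takes the place of $S$.

\begin{prop}\label{finiteplus}
The $KU[[q]]$-module $K^+(M \mm G)$ is dualizable, and
\[
K^+(M \mm G)[q^{-1}] \simeq K^{\an}(M \mm G).
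\]
\end{prop}

\begin{proof}
The isotropy groups of all the $Y^k$ are conjugate to intersections of
isotropy groups for the actions of $T$ on $Y$ and on $F$. There are finitely
many of these intersections. Choose $N$ annihilating all of their component
groups, and let $J = (-1/N,\infty)$. By Corollary \ref{compare} and induction
over cells,
\[
K^+(Y^\bullet) \simeq D^J(Y^\bullet) \otimes_{KU[q]} KU[[q]], \qquad
K^+(Y^\bullet)[q^{-1}] \simeq K^{\an}(Y^\bullet),
\]
and each $K^+(Y^k)$ has finitely generated homotopy groups. The ring
$\Z[[q]]$ is regular of dimension two, and flat over $\Z[q]$. So it is enough
to show that the towers $\{\pi_i\Tot^m D^J(Y^\bullet)\}$ are pro-constant.

Let $\Omega$ be the space of conjugacy classes of $U(n)$, a compact
polyhedron. For a $U(n)$-space $Z$ and an open set $O \subset \Omega$, let
$\cD(Z)(O)$ be the limit of $D^J(H,P)$ over the test loops in $Z \mm U(n)$ with
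holonomy in $O$. Every open cover of a polytope is refined by a finite cover
by polytopes. So $\cD(Z)$ is a sheaf on $\Omega$, by Lemma \ref{sheaf}. Its
global sections are $D^J(Z)$.

We compute its stalk at the class of $x \in U(n)$, when $Z$ is a finite
complex with isotropy conjugate into $T$. Let $C_x$ be the centralizer of
$x$, and put
\[
\tilde C_x = (C_x \times \R)/\langle (x^{-1},1) \rangle .
\]
This is an extension of $\T$ by $C_x$. It has a central one-parameter subgroup
$s$ with holonomy $x$, and it acts on $Z^x$ with $s$ acting trivially. Hence
the $\tilde C_x$-equivariant $K$-theory of $Z^x$ is graded by energy. Write
$KU_{\tilde C_x}(Z^x)_J$ for the summand with energy in $J$. An orbit
$\tilde C_x/H \to Z^x$, with $H$ abelian and containing $s$, gives a test loop
$(H,\{s\})$. Restriction to these test loops is a natural map
\[
\cD(Z)_x \longrightarrow KU_{\tilde C_x}(Z^x)_J .
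\]
We claim it is an equivalence. It suffices to take $Z = U(n)/A$ with
$A \subset T$. Then $\cD(Z)$ is the direct image of the analogous sheaf on $A$,
along the finite map $A \to \Omega$. By Lemma \ref{charts}, the stalk of that
sheaf at $y \in A$ is the colimit of $D^J(H_\sigma,\sigma)$ over the small
polytope neighborhoods $\sigma$ of $y$. Because $J$ is open, this colimit is
$D^J(H_{\{y\}},\{y\})$. On the other hand $Z^x$ has one orbit for each
$y \in A$ conjugate to $x$, with stabilizer $H_{\{y\}}$. This proves the claim.

Each component of $F^x$ is a flag manifold of $C_x$. Holomorphic induction
along one of them is a natural retraction, which contracts the complex
$K^*_{\tilde C_x}\bigl(Y^x \times (F^x)^{\bullet+1}\bigr)$ onto
$K^*_{\tilde C_x}(Y^x)$. The differentials preserve energy, so the summand
with energy in $J$ is also exact in positive degrees.

It follows, stalk by stalk, that the image of $\pi_i\Tot^{m+1}\cD(Y^\bullet)$
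in $\pi_i\Tot^m\cD(Y^\bullet)$ maps isomorphically to a sheaf independent of
$m$. So the towers of homotopy sheaves are pro-constant. Since $\Omega$ has
finite dimension, the spectral sequence for global sections has finitely many
columns, and the towers $\{\pi_i\Tot^m D^J(Y^\bullet)\}$ are pro-constant too.
\end{proof}

\section{Across the cusp}

\noindent
Theorem \ref{tate} provides an $E_\infty$-map $\TMF \to KO((q))$. We first
check that gluing along it gives the usual compactified theory. The argument
follows \cite[\S 4.3]{L1}.

\begin{lem}\label{glue}
$\TMF \times_{KO((q))} KO[[q]] \simeq \Tmf$.
\end{lem}

\begin{proof}
The Tate curve defines a flat representable map from $[\Spec \Z[[q]]/C_2]$ to
$\overline{\cM}_{\rm ell}$, which is an isomorphism along the cusp
\cite[VII]{DR}. Let $\Spec S \to \overline{\cM}_{\rm ell}$ be \'etale. Its
pullback to $\Z[[q]]$ is the spectrum of an \'etale algebra $S'$, on which
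$C_2$ acts freely. The map $S \to (S')^{C_2}$ is flat, and is an isomorphism
modulo the discriminant $\delta$. Lift $S'$, with its action, to an \'etale
$KU[[q]]$-algebra $K_{S'}$, and put
\[
\cO(S) = \cO_{\cM^{\rm or}}(S[\delta^{-1}])
\times_{K_{S'}[q^{-1}]^{hC_2}} K_{S'}^{hC_2}.
\]
This is a sheaf of $E_\infty$-rings. Since the action on $S'$ is free, the
three terms are even. Their $\pi_{2k}$ are the pullbacks of $\omega^k$, with
$\beta$ corresponding to $dz/z$. By formal gluing of modules along $\delta$,
the ring $\cO(S)$ is even with $\pi_{2k} = \omega^k(S)$. We oriented $E$ by
its multiplicative chart, so the identifications of formal groups agree on the
overlap, and they glue as well.

Thus $\cO$ is a sheaf of $E_\infty$-rings on the \'etale site of
$\overline{\cM}_{\rm ell}$ which defines natural elliptic cohomology theories.
By Davies' uniqueness theorem \cite{Da}, any such sheaf is equivalent to the
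Goerss--Hopkins--Miller sheaf. Now take global sections.
\end{proof}

\begin{defn}
For an orbispace $X$, let
\[
\Tmf(X) = \TMF(X) \times_{K^{\an}(X)^{hC_2}} K^+(X)^{hC_2},
\]
and write $\Tmf_G(M) = \Tmf(M \mm G)$.
\end{defn}

\noindent
In words: an equivariant topological modular form is holomorphic when the
class which it defines on the loopspace has been given positive energy.

\begin{thm}\label{cusp}
The functor $X \mapsto \Tmf(X)$ takes colimits of orbispaces to limits of
$E_\infty$-$\Tmf$-algebras. For the trivial group it is the cohomology theory
represented by $\Tmf$. If $G$ is any compact Lie group and $M$ is a finite
$G$-complex, then $\Tmf_G(M)$ is a dualizable $\Tmf$-module, and
\begin{align*}
\TMF \otimes_{\Tmf} \Tmf_G(M) &\simeq \TMF_G(M), \\
KU[[q]] \otimes_{\Tmf} \Tmf_G(M) &\simeq K^+(M \mm G).
\end{align*}
\end{thm}

\begin{proof}
All three terms of the pullback take colimits to limits. The value on a point
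is $\Tmf$ by Lemma \ref{glue}. This proves the first two statements.

A power $x$ of the discriminant lifts to $\pi_*\Tmf$, and
$\TMF = \Tmf[x^{-1}]$. Its image in $\pi_*KO[[q]]$ is a unit times a positive
power of $q$. We claim that extension of scalars is an equivalence of symmetric
monoidal categories
\[
{\rm Mod}(\Tmf) \longrightarrow {\rm Mod}(\TMF)
\times_{{\rm Mod}(KO((q)))} {\rm Mod}(KO[[q]]).
\]
It is fully faithful by Lemma \ref{glue}. Its right adjoint sends a triple
$(N_1,N_{12},N_2)$ to $N_1 \times_{N_{12}} N_2$. If this pullback is zero, then
inverting $x$ shows that $N_1 = 0$, whence $N_{12} = 0$ and $N_2 = 0$. So the
right adjoint is conservative, which proves the claim.

By Galois descent along $KO \to KU$, taking homotopy fixed points identifies
semilinear $C_2$-equivariant $KU[[q]]$-modules with $KO[[q]]$-modules, and
similarly after inverting $q$. Theorem \ref{qexp} and Proposition
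\ref{finiteplus} therefore say that
\[
\bigl(\TMF_G(M),\; K^{\an}(M \mm G)^{hC_2},\; K^+(M \mm G)^{hC_2}\bigr)
\]
is an object of the pullback category. The corresponding $\Tmf$-module is
$\Tmf_G(M)$, which gives both base change formulas. Its components are
dualizable by Propositions \ref{finiteTMF} and \ref{finiteplus}, so it is
dualizable.
\end{proof}

\begin{ex}
If $G$ is finite, the sheaves in the proof of Proposition \ref{finiteplus} are
supported at finitely many points. That proof then identifies $K^+(M \mm G)$
with the product, over the conjugacy classes of $G$, of the $q$-completed
nonnegative-energy parts of $KU_{\tilde C_g}(M^g)$. [Here $C_g$ is the
centralizer in $G$.] This is the equivariant Tate $K$-theory over $\Z[[q]]$
of \cite{De,Ga1}. For a cyclic group of order $n$ and a point, it is free of
rank $n^2$.
\end{ex}

\begin{remark}
For the circle group, the proof of Lemma \ref{abelian} shows that
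$K^+(\bB U(1))$ is free of rank two over $KU[[q]]$, with one even and one odd
generator. This matches the equivalence
$\TMF_{U(1)}({\rm pt}) \simeq \TMF \oplus \Sigma\TMF$ of \cite{GM}. The smooth
locus of the nodal cubic would have given the functions on ${\mathbb G}_m$,
which have infinite rank. On the loopspace the extra functions cancel, because
the energy of a nontrivial character changes as the holonomy goes around the
circle.
\end{remark}

\begin{question}
Does $\Tmf_G$ extend to a genuine $G$-spectrum, in such a way that its values
on Atiyah duals $M^{-TM}$ are computed by the Thom prospectra of \cite{KM}?
\end{question}

\section{Appendix: Descent along polytopes}

\noindent
We use two elementary observations. Let $\cC$ be a poset of polytopes, and
$\cC' \subset \cC$ a subset closed under passing to larger polytopes. Let
$\Z_{\cC'}$ be the presheaf which is $\Z$ on $\cC'$ and zero elsewhere. It is
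right Kan extended from $\cC'$, so its derived limit is the cochain complex of
the nerve $|\cC'|$.

Second, suppose a polyhedral set is covered by a locally finite family of
nonempty convex polyhedral sets, indexed by a poset, and that for each point
there is a smallest index whose set contains it. Then it is homotopy
equivalent to the nerve of that poset. This is the nerve theorem.

\begin{proof}[Proof of Lemma \ref{sheaf}]
The diagram $Q \mapsto \pi_0 D^J(H,Q)$ is a direct sum over $h \in \hat H$.
The summand for $h$ is the kernel of the surjection $\Z_{\cC} \to \Z_{\cC_h}$,
where $\cC_h$ consists of the polytopes $Q$ which meet the convex set
\[
P_h = \{\, s \in P : s(h) \notin J \,\}.
\]
The nerve of $\cC$ is equivalent to $P$, and the nerve of $\cC_h$ to $P_h$. So
the derived limit of this summand is $\Z$ in degree zero if $P_h$ is empty, and
vanishes otherwise. Finite limits commute with direct sums, and the first
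assertion follows from the spectral sequence of the limit. It is preserved by
completion and by inverting $q$.

The poset $\cC$ is cofinal in the sieve which it generates, since a polytope
contained in some member of $\cC$ is contained in a smallest one. So we have
proved descent for a pullback-stable family of sieves generating the topology.
\end{proof}

\begin{proof}[Proof of Lemma \ref{charts}]
Let $(H,P,\varphi)$ be a test loop in $\bB A$, with holonomy $x : P \to A$. We
have
\[
\Map_{\bB\T}(\bB H,\bB H_\sigma) = \Hom_\T(H,H_\sigma) \times BA, \quad
\Map(\bB H_0,\bB A) = \Hom(H_0,A) \times BA.
\]
So the space of morphisms to $(H_\sigma,\sigma)$ is discrete. It is the set of
homomorphisms $\hat H_\sigma \to \hat H$ which fix $q$, cover $\varphi^*$, and
carry $P$ into $\sigma$. There are none unless $x(P) \subset \sigma$.

Suppose $x(P) \subset \sigma$. Such a homomorphism must send $(\lambda,e)$ to
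a lift $h$ of $\varphi^*\lambda$ satisfying $s(h) = e(x(s))$ for all $s \in P$.
For an arbitrary lift $h$, the difference of the two sides is a continuous
integer-valued function on $P$, so it is constant. Multiplying $h$ by a unique
power of $q$ makes it zero. Hence there is exactly one morphism.

Now consider the test loops whose holonomy lies in some simplex of $\Delta$.
They form a covering sieve. Indeed, for any test loop, $x$ lifts to an affine
map from $P$ to the universal cover of a component of $A$, and the preimages of
the lifted simplices are a finite cover of $P$ by polytopes. So the limit of a
sheaf may be computed on this sieve. By the first part, the objects
$(H_\sigma,\sigma)$ span a full subcategory of the sieve equivalent to the
poset $\Delta$. Its inclusion has a left adjoint, which assigns to a test loop
the smallest simplex containing its holonomy. It is therefore cofinal.
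\end{proof}

\begin{proof}[Proof of Lemma \ref{abelian}]
Fix a triangulation $\Delta$. By Lemma \ref{charts}, there is a spectral
sequence with finitely many columns converging to $\pi_*D^J(\bB A)$. Its
$E_2$-term is obtained by adjoining $\beta^{\pm 1}$ to the derived limits of
$\sigma \mapsto \pi_0D^J(H_\sigma,\sigma)$. This diagram is a direct sum over
$\lambda \in \hat A$. Let $C^J_\lambda$ be the derived limit of the summand for
$\lambda$. To describe it, form the infinite cyclic cover
\[
A_\lambda = \{\, (y,e) \in A \times \R \;:\; e \equiv \lambda(y) \bmod \Z \,\}.
\]
The value of the summand at $\sigma$ is free on the lifts $\tilde\sigma$ of
$\sigma$ to $A_\lambda$ with $e(\tilde\sigma) \subset J$, and $q$ acts by the
deck transformation $e \mapsto e+1$.

Suppose $\lambda$ has finite order; there are finitely many such characters.
Then $e$ is locally constant, with values in $\frac1N\Z$. Over each component
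of $A$ the summand is the constant diagram on a free $\Z[q]$-module of rank
one. So $C^J_\lambda$ has finitely generated cohomology, and it is the same for
$J = [0,\infty)$ as for $J = (a,\infty)$ with $-1/N \leq a < 0$.

Suppose $\lambda$ has infinite order. Then $e : A_\lambda \to \R$ is a fiber
bundle with compact fibers. The cokernel of $q$ on our diagram is supported on
the finitely many lifted simplices for which $e(\tilde\sigma)$ lies in $J$ but
not in $J+1$. By the two observations above, the cofiber of $q$ on
$C^J_\lambda$ is the relative cochain complex of the pair
\[
\bigl(\{e \notin J+1\},\; \{e \notin J\}\bigr).
\]
This inclusion is a homotopy equivalence, since $e$ is a fiber bundle. So $q$
acts invertibly, and
\[
C^J_\lambda \simeq C^J_\lambda[q^{-1}] \simeq C^\R_\lambda .
\]
The last complex computes the cohomology of $A$ with coefficients in a local
system of free $\Z[q^{\pm 1}]$-modules of rank one. Along some loop in each
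component its monodromy is $q^m$, with $m > 0$. The fundamental group is
abelian, so this monodromy acts trivially on cohomology. Thus the cohomology
is killed by $1-q^m \in \Sigma$.

After inverting $\Sigma$, only the characters of finite order contribute to
the $E_2$-term. Both assertions follow.
\end{proof}

\end{document}
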